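\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\newcommand{\head}[1]{\vskip .25cm {\it #1}}
\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cN{\mathcal N}
\def\e{\mathfrak e}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\Re{\mathop{\rm Re}}

\begin{document}

\title{Exact growth of the occupation-time variance in $2$-dimensional asymmetric exclusion processes with density $\rho=1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite-range exclusion process on $\Z^2$ with non-zero drift, in equilibrium at density $1/2$, we show that the variance of the occupation time of the origin is asymptotic to a constant times $t(\log t)^{2/3}$. We identify the constant, and prove that the normalized occupation time converges to Brownian motion. The main step is a local limit theorem for the second-class particle, valid at all densities. At density $1/2$ it gives the conjectured decay $t^{-1}(\log t)^{-1/3}$ of the return probability.
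\end{abstract}

\noindent{\sl Abbreviated title}: Occupation times in $2$D asymmetric exclusion\\[.1cm]
{\sl AMS subject classifications}: Primary 60K35; secondary 60F05, 60F17.

\section{Introduction and Results}

At density $1/2$, a second-class particle has no mean velocity, and in $d=2$ it returns to the origin often enough to make the occupation time there superdiffusive. Mode-coupling theory \cite{BKS} predicts that its variance along the drift grows like $t(\log t)^{2/3}$. On this basis, Sethuraman \cite{S} proposed that the return probability decays like $t^{-1}(\log t)^{-1/3}$, and that the occupation-time variance grows like $t(\log t)^{2/3}$. In the sense of Laplace transforms, he proved the lower bound $t\log\log t$ for general rates, and $t(\log t)^{1/2}$ when the drift is along an axis. To our knowledge, neither these bounds nor the upper bound $t\log t$ have been improved since (cf.\ the account in \cite{GYZ}).

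More is known about the spread of the second-class particle. Following \cite{LQSY}, Yau \cite{Yau} found the exponent $2/3$ for the Laplace transform of its variance. Cannizzaro, Moulard and Toninelli \cite{CMT} obtained exact asymptotics for the stochastic Burgers equation. Recently, Moulard \cite{M} proved for exclusion the exact growth of the second-class variance, a central limit theorem for the second-class particle, and convergence of the density field. He assumes that the antisymmetric part of the rates is supported on a line. These results concern macroscopic sets and do not determine the probability of being at one site.

In this article we prove both conjectures, with exact constants and without averaging in time, for all finite-range rates with a drift (Propositions \ref{llt} and \ref{occ}).

\head{Model.} Let $p:\Z^2\to[0,\infty)$ have finite support, and put $s(z)=(p(z)+p(-z))/2$ and $a(z)=(p(z)-p(-z))/2$. We assume throughout that
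$$s \text{ is irreducible}\qquad\text{and}\qquad m=\sum_z zp(z)\neq0 .$$
We write $x_\parallel,x_\perp$ for the coordinates of $x\in\R^2$ in an orthonormal basis whose first vector is $m/|m|$. The exclusion process $\eta(t)$ on $\{0,1\}^{\Z^2}$ has semigroup $T_t$ and generator
$$LF(\eta)=\sum_{x,y}p(y-x)\eta_x(1-\eta_y)\big(F(\eta^{xy})-F(\eta)\big),$$
where $\eta^{xy}$ has the values at $x$ and $y$ exchanged \cite{Liggett}. We start it from the invariant Bernoulli measure $P_\rho$, $0<\rho<1$, and denote by $\<\cdot,\cdot\>_\rho$ the inner product of $L^2(P_\rho)$. The time-reversed process has rates $p(-\cdot)$.

\head{Occupation Times and Second-Class Particles.} Run, under the basic coupling, two systems which initially differ only at the origin and are distributed as $P_\rho$ elsewhere. Let $R(t)$ be the position of the discrepancy and $p_t(0,x)$ the probability that $R(t)=x$. Then
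$$E_\rho[(\eta_0(0)-\rho)(\eta_x(t)-\rho)]=\rho(1-\rho)p_t(0,x).$$
Hence the centered occupation time $X(t)=\int_0^t(\eta_0(u)-\rho)du$ has variance
\begin{equation}\label{var}
\sigma_t^2=2\rho(1-\rho)\int_0^t(t-u)\,p_u(0,0)\,du .
\end{equation}

\head{Transverse Diffusivity.} Our constants involve the diffusivity across the drift, which is given by a Green--Kubo formula. Let $(\tau_xF)(\eta)=F(\eta_{\cdot-x})$, and set
$$\kappa_0=\frac12\sum_zp(z)z_\perp^2>0,\qquad F_\perp=\sum_za(z)z_\perp(\eta_0-\rho)(\eta_z-\rho).$$

\begin{prop}\label{gk}
The limit
$$\kappa=\kappa_0+\frac1{\rho(1-\rho)}\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\sum_x\<\tau_xF_\perp,T_tF_\perp\>_\rho\,dt$$
exists and is finite. If $a$ is supported on a line through the origin, then $\kappa=\kappa_0$. Otherwise $\kappa>\kappa_0$.
\end{prop}

\head{Main Results.} Define
\begin{equation}\label{D}
D=\Big(\frac{3\rho(1-\rho)|m|^2}{8\pi\sqrt\kappa}\Big)^{2/3},\qquad D_t=D(\log t)^{2/3}.
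\end{equation}

\begin{prop}\label{llt}
Let $0<\rho<1$, and write $y=x-(1-2\rho)mt$. Then
$$\lim_{t\to\infty}\ \sup_{x\in\Z^2}\Big|4\pi t\sqrt{\kappa D_t}\;p_t(0,x)-\exp\Big(-\frac{y_\parallel^2}{4D_tt}-\frac{y_\perp^2}{4\kappa t}\Big)\Big|=0 .$$
\end{prop}

\begin{prop}\label{occ}
Let $\rho=1/2$. As $t\to\infty$,
$$p_t(0,0)\sim\frac{1}{(6\pi^2\kappa|m|^2)^{1/3}\;t(\log t)^{1/3}},\qquad
\sigma_t^2\sim\frac{3\,t(\log t)^{2/3}}{4\,(6\pi^2\kappa|m|^2)^{1/3}} .$$
Moreover, $(X(ut)/\sigma_t)_{u\ge0}$ converges in law in $C[0,\infty)$ to standard Brownian motion.
\end{prop}

Proposition \ref{llt} implies the second-class central limit theorem of \cite{M}, with the same constant, and extends it to all rates. An example not covered there is the process with jumps only to the north and east, for which $\kappa>\kappa_0$.

\head{Method.} We study the resolvent at fixed wave number, in the expansion by degree. The removal of the hard core goes back to \cite{LQSY,Yau,B}, and an asymptotically sharp version is in \cite{M}. The self-consistent multiplier with exponent $2/3$ comes from \cite{Yau,CMT}, and the splitting of the degree-raising operator by the size of the created momenta is modeled on \cite{CMT}. Weights in the degree are used as in \cite{LY,SVY}, although the graded sector condition behind those papers is not available here.

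The new estimate is Proposition \ref{res}. Along solutions of the resolvent equation, the flux from degree $n$ to $n+1$ is bounded on average by $n^{9/10}$ times the dissipation, uniformly in the spectral parameter. As $9/10<1$, all moments of the degree are controlled. This yields integrable decay of the characteristic function of $R(t)$. The same flux bound gives uniqueness for the cell problem that defines $\kappa$. No result of the papers just mentioned is assumed.

\section{Some Preliminaries}

We collect here the estimates used in subsections 2.1--2.3. Constants $C$ depend only on $p$ and $\rho$, unless a subscript shows otherwise. Inner products are antilinear in the first argument.

\head{Duality.} Let $\cE_n$ be the family of $n$-point subsets of $\Z^2$. The functions $\Psi_B=\prod_{x\in B}(\eta_x-\rho)/\sqrt{\rho(1-\rho)}$ form an orthonormal basis of $L^2(P_\rho)$. Let $\gamma=2\sqrt{\rho(1-\rho)}$, and let $B_{x,y}$ be the image of $B$ under the transposition of $x$ and $y$. On the coefficients $f$ of $\sum_B f(B)\Psi_B$, the generator acts as $L=S+A^0+A^+-A^-$ (cf.\ \cite[Section 2]{S}), where
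\begin{align*}
(Sf)(B)&=\sum_{x\in B,\,y\notin B}s(y-x)[f(B_{x,y})-f(B)],\\
(A^0f)(B)&=(1-2\rho)\sum_{x\in B,\,y\notin B}a(y-x)[f(B_{x,y})-f(B)],\\
(A^+f)(B)&=\gamma\sum_{\{x,y\}\subset B}a(y-x)[f(B\setminus\{y\})-f(B\setminus\{x\})],\\
(A^-f)(B)&=\gamma\sum_{x\in B,\,y\notin B}a(y-x)f(B\cup\{y\}).
\end{align*}
Each of these operators annihilates functions which are constant on every $\cE_n$.

\head{Fixed Wave Number.} Let $k\in\T^2=(-\pi,\pi]^2$. For $n\ge1$, let $\cH_n$ consist of the functions on $\cE_n$ with
$$f(B+x)=e^{ik\cdot x}f(B),\qquad\|f\|^2=\sum_{[B]}|f(B)|^2<\infty .$$
Brackets indicate a sum over translation classes. Put $\cH=\bigoplus_{n\ge1}\cH_n$, and let $\e\in\cH_1$ be given by $\e(\{x\})=e^{ik\cdot x}$. All estimates below are uniform in $k$.

On $\cH_n$ the four operators have norm at most $Cn$. Also $S$ is symmetric, $A^0$ is antisymmetric, and $A^-=(A^+)^*$. Set
$$\|f\|_1^2=\<f,-Sf\>=\frac12\sum_{[B]}\sum_{x\in B,\,y\notin B}s(y-x)|f(B_{x,y})-f(B)|^2 .$$
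Let $A^0_k$ and $L_k$ be obtained from $A^0$ and $L$ by subtracting $i(1-2\rho)m\cdot k$. Let $\varphi_t$ be the characteristic function of $R(t)-(1-2\rho)mt$.

\begin{prop}\label{fiber}
Let $\lambda=\Re\zeta>0$ and $g\in\cH$. The equation $(\zeta-L_k)u=g$, read degree by degree, has a unique solution $u\in\cH$, and
\begin{equation}\label{energy}
\lambda\|u\|^2+\sum_n\|u_n\|_1^2=\Re\<u,g\>.
\end{equation}
Also, $\<\e,(\zeta-L_k)^{-1}\e\>=\int_0^\infty e^{-\zeta t}\varphi_t(k)dt$.
\end{prop}

{\it Proof.} Define the flux $\Phi_n=\<u_{n+1},A^+u_n\>$, with $\Phi_0=0$. Any solution satisfies
\begin{equation}\label{balance}
\lambda\|u_n\|^2+\|u_n\|_1^2=\Re\big(\<u_n,g_n\>+\Phi_{n-1}-\Phi_n\big).
\end{equation}
Since $\sum|\Phi_n|/n<\infty$, we have $\liminf|\Phi_n|=0$. This gives (\ref{energy}) and uniqueness. For existence, truncate in the degree and take a weak limit.

Let $F$ be local and centered, with coefficients $f$, and put $f^k(B)=\sum_xe^{-ik\cdot x}f(B+x)$. Applying this transform to the coefficients of $\int_0^\infty e^{-\zeta t}T_tF\,dt$, we get for almost every $k$
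\begin{equation}\label{corr}
\<f^k,(\zeta-L)^{-1}f^k\>=\int_0^\infty e^{-\zeta t}\sum_xe^{ik\cdot x}\<\tau_xF,T_tF\>_\rho\,dt .
\end{equation}
The left side is continuous in $k$, by weak compactness and uniqueness. So is the right side, because the basic coupling gives $\sum_x|\<\tau_xF,T_tF\>_\rho|\le C_F$. Thus (\ref{corr}) holds for all $k$. Now take $F=\Psi_{\{0\}}$ and shift $\zeta$. \qed

\head{``Free Particle'' Bounds.} Consider functions on $(\Z^2)^n$ which are multiplied by $e^{ik\cdot x}$ when all coordinates are shifted by $x$. We use the norm $\|v\|^2=\frac1{n!}\sum_{[\x]}|v(\x)|^2$, and write $\cF_n$ for the space of symmetric functions of finite norm. In Fourier terms,
$$v(\x)=\int e^{iq\cdot\x}\,\hat v(q)\,dq,$$
where $dq$ is the uniform probability on $\{q\in(\T^2)^n:\sum q_j=k\}$. Let $|q|^2=\sum|q_j|^2$ and $|q_\parallel|^2=\sum q_{j\parallel}^2$. For a multiplier $M\ge0$, put
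$$\|v\|_M^2=\frac1{n!}\int M|\hat v|^2dq,\qquad\|v\|_1=\|v\|_{|q|^2},\qquad\|v\|_\parallel=\|v\|_{|q_\parallel|^2}.$$
Let $\nabla_{i,z}$ be the difference operator which moves the $i$th coordinate by $z$. By irreducibility, $\|v\|_1^2$ is comparable to $\sum_{i,z}s(z)\|\nabla_{i,z}v\|^2$, uniformly in $n$. So the restriction $\Pi:\cF_n\to\cH_n$ to tuples of distinct points satisfies $\|\Pi v\|\le\|v\|$ and $\|\Pi v\|_1\le C\|v\|_1$.

Let $P^\delta$ be the multiplier $1(|q|\le\delta)$. Call two points {\it close} if their distance is at most the range of $p$. Let $\Delta_1$ and $\Delta_2$ be the tuples (or sets) with at least one and at least two close pairs respectively. The two pairs may overlap. For $\xi\in\T^2$, put
$$q^\xi=(q_1-\xi,\xi,q_2,\dots,q_n),$$
and let $d\xi$ have total mass one. The following hold for $v,w$ not necessarily symmetric and $0<\delta\le\infty$:
\begin{align}
\|1_{\Delta_1}P^\delta v\|&\le Cn\delta\|v\|,\label{T1}\\
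\|1_{\Delta_2}P^\delta v\|&\le Cn^2\min(\delta,1)\|v\|_1,\label{T2}\\
\Big(\int|\hat w(q^\xi)|d\xi\Big)^2&\le C\log(2+|q|^{-1})\int|q^\xi|^2|\hat w(q^\xi)|^2d\xi.\label{T3}
\end{align}
Each is an application of the Schwarz inequality. Fixing one difference $x_i-x_j$ amounts to integrating out one momentum, which ranges over area $O(\delta^2)$. Fixing two differences integrates out two momenta, and $|\cdot|^{-2}$ has integral $O(\delta^2)$ over a ball of radius $\delta$ in $\R^4$. For (\ref{T3}), use $|q^\xi|^2\ge\max(|\xi|^2,|q|^2/2)$. With other constants, (\ref{T1}) and (\ref{T2}) hold when any fixed distance defines closeness.

\begin{prop}\label{ext}
There is a linear map $f\mapsto\tilde f$ from $\cH_n$ to $\cF_n$ with
$$\Pi\tilde f=f,\qquad\|\tilde f\|\le(2n)^C\|f\|,\qquad\|\tilde f\|_1\le(2n)^C\|f\|_1 .$$
Also, if $\cN(B)$ is the number of close pairs in $B$ and $0<\mu\le1/2$, then
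\begin{equation}\label{pairs}
\|\cN^{1/2}f\|^2\le Cn\log(1/\mu)\big(\|f\|_1^2+n\mu\|f\|^2\big).
\end{equation}
\end{prop}

{\it Proof.} Given $\x$, place $n$ particles in turn, the $i$th at the first vacant site among $x_i,x_i+(1,0),x_i+(2,0),\dots$. The resulting set $\pi(\x)$ contains every $x_i$. It does not depend on the order of placement, as one sees by exchanging two consecutive particles. Call $n-\#\{x_1,\dots,x_n\}$ the excess of $\x$. Let $\tilde f(\x)=f(\pi(\x))$ if the excess is at most $3$, and $\tilde f(\x)=0$ otherwise. A given set is the image of at most $(2n)^Cn!$ tuples of excess at most $3$. This bounds $\|\tilde f\|$.

Suppose one coordinate of $\x$ makes an $s$-step. Placing that particle last shows that $\pi(\x)$ changes by moving one point a distance at most $Cn$. The transposition of $0$ and $z$ is a product of $O(|z|)$ transpositions along $s$-steps, so
$$\sum_{B\in\cE_n}|f(B_{0,z})-f(B)|^2\le C|z|^2\|f\|_1^2 .$$
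Hence steps between tuples of excess at most $3$ contribute at most $(2n)^C\|f\|_1^2$ to $\|\tilde f\|_1^2$. This settles $n\le4$. If $\x$ has excess $3$, then $\pi(\x)\in\Delta_2$. So for $n>4$ the remaining steps contribute at most $(2n)^C\|1_{\Delta_2}f\|^2$.

For $E\in\cE_j$ define $\phi_j(E)=(\sum_{B\supset E}|f(B)|^2)^{1/2}$, a function with wave number $0$. The map $B\mapsto B_{x,y}$ takes the supersets of $E$ onto those of $E_{x,y}$. Counting, and the triangle inequality in $\ell^2$, therefore give
$$\|\phi_j\|^2=\binom nj\|f\|^2,\qquad\|\phi_j\|_1^2\le\binom{n-1}{j-1}\|f\|_1^2 .$$
(This is a lattice form of the inequality in \cite{HO}.) Applying (\ref{T2}) to $\tilde\phi_3$ and $\tilde\phi_4$,
$$\|1_{\Delta_2}f\|^2\le\|1_{\Delta_2}\phi_3\|^2+\|1_{\Delta_2}\phi_4\|^2\le Cn^3\|f\|_1^2 ,$$
which completes the bound on $\|\tilde f\|_1$. Finally, $\|\cN^{1/2}f\|=\|1_{\Delta_1}\phi_2\|$. The Schwarz inequality for the Fourier transform of $\tilde\phi_2$ gives $\sup\phi_2^2\le C\log(1/\mu)(\|\phi_2\|_1^2+\mu\|\phi_2\|^2)$, and (\ref{pairs}) follows. \qed

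The powers of $n$ disappear at low momenta. Define
$$\delta_n=(2n)^{-C_0},\qquad Jf=P^{\delta_n}\tilde f\quad(f\in\cH_n).$$
In Propositions \ref{Jprop} and \ref{comp} and their proofs, the exponents in factors $(2n)^C$ do not depend on $C_0$. We fix $C_0\ge10$ so large that each such factor is at most $\delta_n^{-1/2}$.

\begin{prop}\label{Jprop}
For $f\in\cH_n$ and $v=P^{\delta_n}v\in\cF_n$,
\begin{gather}
\|Jf\|\le C\|f\|,\qquad\|Jf\|_1\le\|P^{2\delta_n}\tilde f\|_1\le C\|f\|_1,\label{J1}\\
\|f-\Pi Jf\|\le\delta_n^{-2}\|f\|_1,\label{J2}\\
\|J\Pi v-v\|\le\|v\|_1.\label{J3}
\end{gather}
\end{prop}

{\it Proof.} Outside $\Delta_1$, the function $\tilde f$ and its differences along $s$-steps agree with those of $f$. The parts on $\Delta_1$ are handled by Proposition \ref{ext} and the adjoint of (\ref{T1}). This proves (\ref{J1}). For (\ref{J2}), write $f-\Pi Jf=\Pi(1-P^{\delta_n})\tilde f$.

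The function $h=\widetilde{\Pi v}-v$ is supported in $\Delta_1$, and $\|h\|_1\le(2n)^C\|v\|_1$. By (\ref{T1}), $\|P^\delta h\|\le\|h\|/2$ when $\delta$ is a small multiple of $1/n$. Hence $\|h\|\le2\|(1-P^\delta)h\|\le Cn\|h\|_1$. Since $J\Pi v-v=P^{\delta_n}1_{\Delta_1}h$, another use of (\ref{T1}) gives (\ref{J3}). \qed

\head{The Main Part of $A^+$.} For $v\in\cF_n$ and $w\in\cF_{n+1}$, let
\begin{align}
Q(w,v)&=\frac\gamma{2(n-1)!}\sum_za(z)\sum_{[x,\y]}\overline{w(x,x+z,\y)}\,[v(x,\y)-v(x+z,\y)]\nonumber\\
&=\frac\gamma{2(n-1)!}\iint\overline{\hat w(q^\xi)}\,\alpha(q_1,\xi)\,\hat v(q)\,d\xi\,dq.\label{Q}
\end{align}
Here $\y\in(\Z^2)^{n-1}$ and
$$\alpha(q_1,\xi)=\sum_za(z)e^{-i\xi\cdot z}(1-e^{iq_1\cdot z})=-im\cdot q_1+O(|q_1||q^\xi|).$$
The terms in which $(x,x+z,\y)$ has distinct coordinates add up to $\<\Pi w,A^+\Pi v\>$. In the others, $(x,x+z,\y)\in\Delta_2$ and $(x,\y)\in\Delta_1$. So (\ref{T1}) and (\ref{T2}) give
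\begin{equation}\label{core}
|\<\Pi w,A^+\Pi v\>-Q(w,v)|\le(2n)^C\delta\|w\|_1\|v\|_1\qquad\text{if }w=P^\delta w\text{ or }v=P^\delta v .
\end{equation}

Define $V:\cF_n\to\cF_{n+1}$ by letting $\<w,Vv\>$ be (\ref{Q}) with $\alpha$ replaced by $-i(m\cdot q_1)1_{\Omega(q)}(\xi)$, where
$$\Omega(q)=\{\xi:\ \min(|\xi|,|q_1-\xi|)>|q|,\ \ |q^\xi|\le\delta_{n+1}\}.$$
Then $V=P^{\delta_{n+1}}VP^{\delta_n}$, and $V$ preserves the property of having Fourier support in $\{|q|>\mu\}$. For $\xi\in\Omega(q)$, the first two entries of $q^\xi$ are strictly larger in norm than all the others. Thus the terms which arise on symmetrizing have disjoint supports, and $\widehat{Vv}(q^\xi)=-i\gamma(m\cdot q_1)\hat v(q)$. Consequently, for a symmetric multiplier $M$, the operator $V^*MV$ is again a multiplier:
\begin{equation}\label{diag}
V^*MV=\frac{\gamma^2|m|^2}2\sum_{j=1}^nq_{j\parallel}^2I_j(q),\qquad I_1(q)=\int_{\Omega(q)}M(q^\xi)\,d\xi ,
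\end{equation}
where $I_j$ is $I_1$ with $q_1$ and $q_j$ exchanged. The choices $M=1$ and $M=|q|^{-2}$ show that
\begin{equation}\label{crude}
\|Vv\|\le C\|v\|_\parallel,\qquad|\<w,Vv\>|\le C\|w\|_1\|v\| .
\end{equation}
From now on, multipliers in degree $n$ are considered on $\{|q|\le\delta_n\}$. Let
$$\ell(q)=\log|q|^{-2},\qquad\Gamma(q)=|q_\parallel|^2\,\ell(q)^{2/3},$$
with $\Gamma(0)=0$. Note that $\Gamma\le C|q|$.

\begin{prop}\label{mult}
For $\beta>0$,
\begin{equation}\label{M1}
V^*(|q|^2+\beta\Gamma)^{-1}V\le C\beta^{-1/2}\Gamma .
\end{equation}
For $\beta\ge1$ and $\nu\ge0$,
\begin{equation}\label{M2}
\Gamma\le C\beta^{1/2}\,V^*(\nu+|q|^2+\beta\Gamma)^{-1}V+C_\beta\log(2n)|q|^2+C\nu .
\end{equation}
\end{prop}

{\it Proof.} In polar coordinates, for a constant $b>0$ and a positive function $c$,
\begin{equation}\label{polar}
\int_{y_0<\ell(\xi)<y_1}\frac{d\xi}{b\,\xi_\perp^2+c(\ell(\xi))\,\xi_\parallel^2}=\frac1{4\pi}\int_{y_0}^{y_1}\frac{dy}{\sqrt{b\,c(y)}}\qquad(0\le y_0<y_1).
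\end{equation}
On $\Omega(q)$ we have $|\xi|^2\le|q^\xi|^2\le6|\xi|^2$, and so $\Gamma(q^\xi)\ge\frac12\xi_\parallel^2\ell(\xi)^{2/3}$. Then (\ref{diag}) and (\ref{polar}), with $y_0=0$ and $y_1=\ell(q)$, give (\ref{M1}).

The last two terms of (\ref{M2}) dominate $\Gamma$ unless $\nu\le|q|\le\delta_{n+1}^8$ and $\beta|q|\ell(q)^{2/3}\le1$. In that case $\Omega(q)$ contains the annulus $|q|^{1/2}\le|\xi|\le|q|^{1/4}$. On it, since $|q^\xi_\parallel|^2\le3\xi_\parallel^2+2|q|^2$,
$$\nu+|q^\xi|^2+\beta\Gamma(q^\xi)\le C\big(\xi_\perp^2+\beta\ell(q)^{2/3}\xi_\parallel^2\big).$$
By (\ref{polar}), each $I_j$ is at least $C^{-1}\beta^{-1/2}\ell(q)^{2/3}$. \qed

\head{Comparison Bounds.} Put $K_n=n^{3/5}$, so that $\sqrt{n\log(2n)}\le CK_n$.

\begin{prop}\label{comp}
Let $f\in\cH_n$. If $w=P^\delta w\in\cF_{n+1}$ with $\delta\le\delta_{n+1}$, then
\begin{equation}\label{A1}
|\<\Pi w,A^+f\>-\<w,VJf\>|\le\|w\|_1\big((2n)^C\delta\|f\|_1+CK_n\|P^{2\delta}\tilde f\|_\parallel\big).
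\end{equation}
If $g\in\cH_{n+1}$, then
\begin{equation}\label{A2}
|\<g,A^+f\>-\<Jg,VJf\>|\le CK_n\|f\|_1\|g\|_1 .
\end{equation}
If $v=P^\delta v\in\cF_n$ with $\delta\le\delta_n$, then
\begin{equation}\label{A0}
|\<A^0_k\Pi v,f\>|\le(2n)^C\delta^{1/2}\|v\|_1\|f\|_1 .
\end{equation}
\end{prop}

{\it Proof.} For (\ref{A1}), first replace $\<\Pi w,A^+f\>$ by $Q(w,\tilde f)$, using (\ref{core}). Next replace $\alpha$ by $-im\cdot q_1$. As $|\xi|\le\delta$, the Schwarz inequality bounds the cost by $(2n)^C\delta\|w\|_1\|f\|_1$. There remains the integral over $\xi\notin\Omega(q)$. On the support of $\hat w(q^\xi)$, this condition forces $|\xi|\le2|q|$, and also $|q|\le2\delta$. We apply the Schwarz inequality with weight $|\xi|^2+|q|^2/n$. By the symmetry of $w$,
$$\frac1{(n-1)!}\iint\Big(|\xi|^2+\frac{|q|^2}n\Big)|\hat w(q^\xi)|^2d\xi\,dq\le Cn\|w\|_1^2 .$$
The inverse of the weight has integral at most $C\log(2n)$ over $|\xi|\le2|q|$. So the remaining integral is at most $C\sqrt{n\log(2n)}\,\|w\|_1\|P^{2\delta}\tilde f\|_\parallel$.

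For (\ref{A2}), apply (\ref{A1}) to $w=Jg$ and use (\ref{J1}). The remainder $g'=g-\Pi Jg$ has $\|g'\|_1\le C\|g\|_1$ and $\|g'\|\le\delta_{n+1}^{-2}\|g\|_1$. Since $|a|\le s$, inequality (\ref{pairs}) with $\mu=\delta_{n+1}^4/(n+1)$ gives
$$|\<g',A^+f\>|\le C\|\cN^{1/2}g'\|\,\|f\|_1\le CK_n\|g\|_1\|f\|_1 .$$

The bound (\ref{A0}) is needed only when $\rho\ne1/2$, and we drop the factor $1-2\rho$. Let $Z=\sum_{j,z}a(z)\nabla_{j,z}-im\cdot k$. Its symbol is $i\sum_{j,z}a(z)\sin(q_j\cdot z)-im\cdot k$. This is $O(|q|^3)$ when $|q|\le\delta_n$, for then $\sum q_j=k$ in $\R^2$. Hence $|\<Zv,\tilde f\>|\le C\delta\|v\|_1\|\tilde f\|_1$. Define
$$h_{12}(x,x',\y)=1(x=x')\,Zv(x,x,\y)+a(x'-x)[v(x',x',\y)-v(x,x,\y)],$$
and similarly $h_{ij}$ for the other pairs. By (\ref{T1}), the function $h=Zv-\sum_{i<j}h_{ij}$ has norm at most $(2n)^C\delta\|v\|_1$. It equals $A^0_k\Pi v$ on tuples of distinct points, and it vanishes on the other tuples outside $\Delta_2$. So by (\ref{T2}) we may replace $\<A^0_k\Pi v,f\>$ by $\<h,\tilde f\>$.

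It remains to bound $\<h_{12},\tilde f\>$. For $q$ with $n-1$ entries, the symbol of $Z$ at $q^\xi$ is $O(\sqrt n|q|)$, because the sine is odd. Thus, for each of the finitely many relevant $z$, the transform of $(x,\y)\mapsto h_{12}(x,x+z,\y)$ is supported in $|q|\le2\delta$ and bounded by $C\sqrt n|q|\int|\hat v(q^\xi)|d\xi$. Parseval's identity and (\ref{T3}), applied to both $v$ and $\tilde f$, give $|\<h_{12},\tilde f\>|\le C\sqrt n\,\delta\log(1/\delta)\|v\|_1\|\tilde f\|_1$. \qed

Combining (\ref{A2}) and (\ref{M1}), we have for all $\beta>0$, $f\in\cH_n$ and $g\in\cH_{n+1}$,
\begin{equation}\label{form}
|\<g,A^+f\>|\le CK_n\|f\|_1\|g\|_1+C\|Jf\|_\Gamma\big(\beta^{-1/4}\|g\|_1+\beta^{1/4}\|Jg\|_\Gamma\big).
\end{equation}

\head{Resolvent Bounds.} Let $\Sigma(k)=|k|^2+k_\parallel^2\log^{2/3}(2+|k|^{-2})$.

\begin{prop}\label{res}
For each $r\ge0$ there are $r'$ and $C_r$ such that, for all $k$ and all $\zeta$ with $\lambda=\Re\zeta>0$, the solution of $(\zeta-L_k)u=g$ satisfies
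$$\sum_nn^r\Big(\|u_n\|_1^2+\|Ju_n\|_\Gamma^2+\big(|\zeta|+\Sigma(k)\big)\|u_n\|^2\Big)\le\frac{C_r}\lambda\sum_nn^{r'}\|g_n\|^2 .$$
\end{prop}

{\it Proof.} Set
\begin{gather*}
b_n=\|(1-P^\mu)Ju_n\|_\Gamma,\qquad c_n=\min(|\zeta|^{1/2},\delta_n^2)\|u_n\|,\\
d_n=\|u_n\|_1+\lambda^{1/2}\|u_n\|+\lambda^{-1/2}\|g_n\|,
\end{gather*}
and let all three vanish for $n=0$. In Step 1 we allow any $\mu\ge0$, for later use. In the other steps $\mu=0$.

{\it Step 1.} We show that for every $\epsilon>0$,
\begin{equation}\label{step1}
b_n\le C_\epsilon\big(K_n(d_n+d_{n+1}+d_{n+2})+c_n+c_{n+1}\big)+\epsilon b_{n+2}.
\end{equation}
If $|\zeta|\ge\delta_{n+1}^4$, this follows from $\Gamma\le C\log(2n)|q|^2+C\delta_{n+1}^4$. Otherwise $c_j=|\zeta|^{1/2}\|u_j\|$ for $j=n,n+1$. Take $\beta\ge1$ and let
$$H=|\zeta|+|q|^2+\beta\Gamma,\qquad v=H^{-1}V(1-P^\mu)Ju_n .$$
By (\ref{diag}), $\<v,VJu_n\>=\|v\|_H^2$. Pairing the equation in degree $n+1$ with $\Pi v$ gives
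$$\<\Pi v,A^+u_n\>=\<\Pi v,(\zeta-S-A^0_k)u_{n+1}-g_{n+1}\>+\<\Pi v,A^-u_{n+2}\>.$$
By (\ref{A1}), the left side is $\|v\|_H^2+O(K_nd_n\|v\|_H)$. By (\ref{A0}), the first term on the right is $O((c_{n+1}+d_{n+1})\|v\|_H)$. By (\ref{A2}), (\ref{J3}) and (\ref{crude}), the last term is
$$\<Vv,(1-P^\mu)Ju_{n+2}\>+O(K_nd_{n+2}\|v\|_H).$$
By (\ref{M1}) with parameter $1$, this inner product is at most $C\|v\|_\Gamma(d_{n+2}+b_{n+2})$ in modulus, and $\|v\|_\Gamma\le\beta^{-1/2}\|v\|_H$. Therefore
$$\|v\|_H\le CK_n(d_n+d_{n+1}+d_{n+2})+Cc_{n+1}+C\beta^{-1/2}b_{n+2}.$$
On the other hand, (\ref{M2}) gives $b_n\le C\beta^{1/4}\|v\|_H+C_\beta K_nd_n+Cc_n$. The resulting coefficient of $b_{n+2}$ is $C\beta^{-1/4}$, and (\ref{step1}) follows for large $\beta$.

{\it Step 2.} We show that for every $\epsilon>0$,
\begin{equation}\label{step2}
c_n\le\sum_{|j-n|\le1}(C_\epsilon K_nd_j+\epsilon b_j).
\end{equation}
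Let $f=\Pi Ju_n$. From $\|u_n\|^2\le2|\<f,u_n\>|+\|u_n-f\|^2$ and (\ref{J2}), we get $c_n^2\le2|\<f,\zeta u_n\>|+d_n^2$. By Proposition \ref{Jprop}, $\|f\|\le C\|u_n\|$, $\|f\|_1\le Cd_n$ and $\|Jf\|_\Gamma\le b_n+Cd_n$. The equation in degree $n$ and (\ref{A0}) then give
$$c_n^2\le Cd_n^2+2|\<f,A^+u_{n-1}\>|+2|\<u_{n+1},A^+f\>| .$$
Now use (\ref{form}) with small $\beta$, followed by Young's inequality.

{\it Step 3.} Let $\psi_n>0$ be bounded, with $\psi_n\le\psi_{n+1}\le2\psi_n$. The sequences $b,c,d$ are square summable, by (\ref{energy}) and (\ref{J1}). Divide (\ref{step1}) and (\ref{step2}) by $K_n$ and take norms in $\ell^2(\psi)$. Choosing $\epsilon$ small, first in (\ref{step1}) and then in (\ref{step2}), we obtain
\begin{equation}\label{sum}
\sum\psi_nK_n^{-2}(b_n^2+c_n^2)\le C\sum\psi_nd_n^2 ,
\end{equation}
with $C$ independent of $\psi$. Next, (\ref{form}) with $\beta=K_n^{-2}$ gives
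$$|\Phi_n|\le CK_n^{3/2}\big(d_n^2+d_{n+1}^2+K_n^{-2}(b_n^2+b_{n+1}^2)\big).$$
Together these yield the flux bound
\begin{equation}\label{flux}
\sum\psi_nn^{-9/10}|\Phi_n|\le C\sum\psi_nd_n^2 .
\end{equation}
Take $\psi_n=(n_0+\min(n,N))^r$ with $n_0\ge2r$, so that $\psi_{n+1}-\psi_n\le2r\psi_n/(n_0+n)$. Multiplying (\ref{balance}) by $\psi_n$ and summing by parts,
\begin{align*}
\sum\psi_nd_n^2&\le\frac C\lambda\sum\psi_n\|g_n\|^2+C\sum(\psi_{n+1}-\psi_n)|\Phi_n|\\
&\le\frac C\lambda\sum\psi_n\|g_n\|^2+Crn_0^{-1/10}\sum\psi_nd_n^2 .
\end{align*}
Choose $n_0$ large and let $N\to\infty$. With (\ref{sum}), we get for every $r$
\begin{equation}\label{moments}
\sum n^r(b_n^2+c_n^2+d_n^2)\le\frac{C_r}\lambda\sum n^{r+2}\|g_n\|^2 .
\end{equation}

{\it Step 4.} If $|\zeta|\le1$, then $|\zeta|\|u_n\|^2\le\delta_n^{-4}c_n^2$. If $|\zeta|>1$, then $\|u_j\|=\delta_j^{-2}c_j$, and the equation gives $|\zeta|\|u_n\|^2\le d_n^2+Cn\sum_{|j-n|\le1}\|u_j\|^2$.

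On $\{|q|\le\delta_n\}$ we have $\Sigma(k)\le Cn(|q|^2+\Gamma(q))$. When $|q|^2\ge|k|$, this follows from $\Sigma(k)\le C|k|$. Otherwise it follows from $k=\sum q_j$ and $\ell(q)\ge\log|k|^{-1}$. By (\ref{J2}), then, $\Sigma(k)\|u_n\|^2\le Cnb_n^2+C\delta_n^{-4}d_n^2$. All these losses are powers of $n$, so (\ref{moments}) completes the proof. \qed

\subsection{Proof of Proposition \ref{gk}}

In this subsection $k=0$. A family $\chi=(\chi_n)_{n\ge2}$ of translation invariant functions on the $\cE_n$ has {\it finite energy} if $\sum\|\chi_n\|_1^2<\infty$. The $\chi_n$ need not be square summable. We put $\chi_1=0$.

\begin{prop}\label{liouville}
If $\chi$ has finite energy and $L\chi=0$ on $\cE_n$ for all $n\ge2$, then each $\chi_n$ is constant.
\end{prop}

{\it Proof.} By the path argument in Proposition \ref{ext}, now with constants depending on $n$, the function $\chi_n\circ\pi$ has square summable gradient on $(\Z^2)^n/\Z^2\cong\Z^{2n-2}$. Such a function is a limit of finitely supported ones in the Dirichlet seminorm, since harmonic functions with square summable gradient are constant. Symmetrizing and restricting, we see that $\chi_n$ is a $\|\cdot\|_1$-limit of elements of $\cH_n$.

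In each degree, $S$, $A^0$ and $A^+$ are bounded from $\|\cdot\|_1$ to $\|\cdot\|$, by their definitions. So is $A^-$, by (\ref{A2}) and (\ref{crude}). We extend $J$ and $\Pi$ by $\|\cdot\|_1$-continuity, identifying functions which differ by a constant. The $\|\cdot\|_1$ bounds in (\ref{J1}), as well as (\ref{J2}) and (\ref{J3}), remain true. Proposition \ref{comp} and (\ref{form}) remain true as long as one argument is square summable.

For $\mu>0$, the test function $v$ in Step 1 above is square summable. So (\ref{step1}) holds for $u=\chi$, with $\zeta=0$, $c_n=0$ and $d_n=\|\chi_n\|_1$. Since $b_n\le C_\mu d_n$, we may sum as in (\ref{sum}). Letting $\mu\downarrow0$ gives
$$\sum K_n^{-2}\|J\chi_n\|_\Gamma^2\le C\sum\|\chi_n\|_1^2 .$$

Put $f_n^\mu=\chi_n-\Pi P^\mu J\chi_n$. It belongs to $\cH_n$ by (\ref{J2}). By (\ref{J3}), it tends to $\chi_n$ in the seminorm $\|\cdot\|_1+\|J\cdot\|_\Gamma$ as $\mu\downarrow0$. By (\ref{form}), the numbers $\<f^\mu_{n+1},A^+\chi_n\>$ and $\<A^-\chi_{n+1},f_n^\mu\>$ therefore have a common limit $\Phi_n$. As in (\ref{flux}), $\sum n^{-9/10}|\Phi_n|<\infty$.

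By (\ref{J2}) and (\ref{A0}), the antisymmetric form $\<f,A^0g\>$ is bounded by $C_n\|f\|_1\|g\|_1$. Hence $\Re\<f_n^\mu,A^0\chi_n\>\to0$. Pairing the equation with $f_n^\mu$ now gives $\|\chi_n\|_1^2=\Re(\Phi_{n-1}-\Phi_n)$, with $\Phi_1=0$. Thus $\sum_{j\le n}\|\chi_j\|_1^2\le|\Phi_n|$, and $\liminf|\Phi_n|=0$. So all energies vanish. Since any two sets in $\cE_n$ are joined by $s$-steps, $\chi_n$ is constant. \qed

Define $W\in\cH_2$ by $W(\{x,x+z\})=-\gamma a(z)z_\perp$, and let $\chi^\lambda=(\lambda-L)^{-1}W$. Its degree one part vanishes, because $A^-=0$ on $\cH_2$ when $k=0$. By (\ref{corr}), the limit which defines $\kappa-\kappa_0$ is that of $\<W,\chi^\lambda\>$.

The function $W$ is supported on finitely many classes, and its sum over them is zero since $m_\perp=0$. Hence
$$\lambda\|\chi^\lambda\|^2+\sum\|\chi^\lambda_n\|_1^2=\<W,\chi^\lambda\>\le C\|\chi_2^\lambda\|_1 ,$$
and all these terms are bounded. Along subsequences of $\lambda\downarrow0$, each $\chi_n^\lambda$ therefore converges pointwise modulo constants. Any limit $\chi^*$ has finite energy and solves the cell problem
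\begin{equation}\label{cell}
-L\chi^*=W\qquad\text{on }\cE_n,\ n\ge2 .
\end{equation}
By Proposition \ref{liouville}, the solution is unique modulo constants. So $\kappa$ exists, and by Fatou's lemma
$$\kappa-\kappa_0=\<W,\chi^*\>\ge\sum\|\chi_n^*\|_1^2 .$$
By (\ref{cell}), this is positive unless $W=0$, that is, unless $a$ is supported on $\R m$. \qed

\subsection{Proof of Proposition \ref{llt}}

We first find the limit of the resolvent. For $\lambda>0$ let
$$G(q)=\lambda+\kappa|q|^2+D\,\Gamma(q).$$

\begin{prop}\label{limit}
As $\lambda\downarrow0$ and $k\to0$, we have $\lambda\<\e,(\lambda-L_k)^{-1}\e\>-\lambda/G(k)\to0$.
\end{prop}

{\it Proof.} Fix a sequence $(\lambda,k)\to0$. Let $g=\sqrt\lambda\,\e$, $u=(\lambda-L_k)^{-1}g$ and $U_n=Ju_n$, with $U_0=0$. By Proposition \ref{res},
\begin{equation}\label{apriori}
\sqrt\lambda\|u_n\|+\|u_n\|_1+\|U_n\|_G\le C/n .
\end{equation}
In Steps 1--3 the degree $n$ is fixed, and error terms may depend on it.

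{\it Step 1.} We show that, uniformly in $\lambda$,
\begin{equation}\label{M3}
V^*G^{-1}V=D\,\Gamma+o(G)\qquad\text{as }|q|\to0 .
\end{equation}
Write $\ell=\ell(q)$. If $\lambda\ge\ell|q|^2$, then $\Gamma=o(G)$, and (\ref{M1}) suffices. Otherwise, uniformly on the annulus $\ell|q|\le|\xi|\le1/\ell$,
$$G(q^\xi)=(2+o(1))\big(\kappa\xi_\perp^2+D\ell(\xi)^{2/3}\xi_\parallel^2\big).$$
Indeed, there $\lambda\le|\xi|^2/\ell$, $\ell(\xi)\to\infty$, and $|q^\xi|^2$ and $|q^\xi_\parallel|^2$ differ from $2|\xi|^2$ and $2\xi_\parallel^2$ by $O(|\xi|^2/\ell)$. The rest of $\Omega(q)$ contributes $O(\log\ell)$ to the integrals in (\ref{diag}). By (\ref{polar}), $I_j\sim3\ell^{2/3}/(16\pi\sqrt{\kappa D})$. Finally, (\ref{D}) says exactly that $3\gamma^2|m|^2/(32\pi\sqrt{\kappa D})=D$.

{\it Step 2.} Suppose that, along a subsequence, we are given $\delta\to0$ and $v=P^\delta v\in\cF_n$ with $\|v\|_G\le1$. We claim that
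\begin{equation}\label{eq}
\big\<v,\ (\lambda+\kappa|q|^2)U_n-VU_{n-1}+V^*U_{n+1}-g_n\big\>\to0 .
\end{equation}
We may assume that $\<v,|q|^2U_n\>$ has a limit $\theta$. Since $\ell(q)\to\infty$ on $\{|q|\le2\delta\}$, we have
\begin{equation}\label{par}
\|v\|_\parallel\to0,\qquad\|P^{2\delta}\tilde u_j\|_\parallel\to0\quad\text{for each }j.
\end{equation}
Pair the equation in degree $n$ with $\Pi v$. The free version of $-S$ has symbol
$$\sum_{j,z}s(z)(1-\cos q_j\cdot z)=\kappa_0|q|^2+O(|q_\parallel||q|+|q|^4).$$
So by (\ref{T1}) and (\ref{par}), $\<\Pi v,(\lambda-S)u_n\>=\<v,(\lambda+\kappa_0|q|^2)U_n\>+o(1)$. The $A_k^0$ term tends to zero by (\ref{A0}). By (\ref{A1}) and (\ref{par}), $\<\Pi v,A^+u_{n-1}\>=\<v,VU_{n-1}\>+o(1)$. Thus (\ref{eq}) reduces to
\begin{equation}\label{minus}
\<A^+\Pi v,u_{n+1}\>=\<Vv,U_{n+1}\>+(\kappa-\kappa_0)\theta+o(1).
\end{equation}

By (\ref{core}), the left side is $\overline{Q(\tilde u_{n+1},v)}+o(1)$. We expand
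$$\alpha(q_1,\xi)=-im\cdot q_1-iq_{1\perp}\sum_za(z)z_\perp e^{-i\xi\cdot z}+O\big(|q_{1\parallel}||\xi|+|q_1|^2\big).$$
The remainder contributes $o(1)$, by (\ref{par}) and (\ref{T3}). The first term contributes $\<Vv,U_{n+1}\>+o(1)$, by (\ref{par}) and the bound $\int_{\xi\notin\Omega(q)}|q^\xi|^{-2}d\xi\le C_n$. To express the second term, define $h$ by $\hat h=iq_{1\perp}\hat v$, so that $\|h\|=O(1)$. For a finite non-empty set $E$, put
$$u_E(x,\y)=\tilde u_{n-1+|E|}(x+E,\y),\qquad\Lambda(E)=\frac1{(n-1)!}\sum_{[x,\y]}\overline{h(x,\y)}\,u_E(x,\y).$$
The second term then contributes $\frac12\sum_zW(\{0,z\})\Lambda(\{0,z\})$.

{\it Step 3.} We identify the limit of $\Lambda$. If $|E|=|E'|$, then $\|u_E-u_{E'}\|=O(1)$ by (\ref{apriori}). Passing to a further subsequence, we may assume that
$$\Lambda(E)-\Lambda(E')\to\chi(E)-\chi(E')\qquad\text{whenever }|E|=|E'|,$$
for some function $\chi$. For a fixed $l$, let $h'$ equal $h$ on the tuples whose coordinates are more than $l$ apart, and zero elsewhere. By (\ref{T1}), $\|h-h'\|\to0$. So $h'$ may replace $h$ in these limits, and also $\|\nabla_{i,z}h'\|\to0$. We establish four properties of $\chi$.

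(a) {\it In degree one, $\chi(\{y\})-\chi(\{0\})=\theta y_\perp$.} Indeed, this difference is the limit of
$$\frac1{(n-1)!}\int\overline{iq_{1\perp}\hat v}\,(e^{iq_1\cdot y}-1)\,\hat U_n\,dq ,$$
and the parallel components drop out by (\ref{par}).

(b) {\it In degrees at least two, $\chi$ is translation invariant.} By (\ref{T3}) if $|E|=2$, and by (\ref{T2}) if $|E|\ge3$,
\begin{equation}\label{uE}
\int\frac{|\hat u_E(q)|^2}{\log(2+|q|^{-1})}\,dq=O(1).
\end{equation}
Since $h=P^\delta h$, it follows for all $i\le n$ and $z$ that
\begin{equation}\label{slow}
\<h,\nabla_{i,z}u_E\>=O\big(\delta\log^{1/2}(1/\delta)\big)\to0 .
\end{equation}
The case $i=1$ is the assertion.

(c) {\it The family $(\chi_j)_{j\ge2}$ has finite energy.} Take finitely many triples $(E,x',y')$, distinct modulo translation, with $x'\in E$, $y'\notin E$ and $s(y'-x')>0$. Choose $l$ large compared with their diameters. By the Schwarz inequality and $\|v\|_1^2\le1/\kappa$,
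$$|\chi(E_{x',y'})-\chi(E)|^2\le\liminf\frac1{\kappa(n-1)!}\sum_{[x,\y]}{}'\,|u_{E_{x',y'}}-u_E|^2 ,$$
where the sum is over $l$-separated tuples. Each summand is a squared difference of $u$ along one step of the set $(x+E)\cup\y$. The step determines $x+E$, as the cluster in which it occurs, and it determines $\y$ up to order. So the total energy of the chosen triples is at most $\kappa^{-1}\limsup\sum_j\|u_j\|_1^2\le C$.

(d) {\it If $|E|\ge2$, then $(L\chi)(E)=0$.} Take $l$ large. Evaluate the equation $(\lambda-L_k)u=0$ at $(x+E)\cup\y$, multiply by $\overline{h'(x,\y)}/(n-1)!$ and sum over $[x,\y]$. By separation, $L$ splits into a part acting on $x+E$ and parts acting on the single points $y_i$. The first part tends to $(L\chi)(E)$, because its coefficients sum to zero in each degree. We check that the other terms vanish in the limit.

The scalar terms do so since $\lambda\|u_E\|=O(\sqrt\lambda)$, and since $|k|\|u_E\|\to0$ by (\ref{uE}) and $|q|\ge|k|/\sqrt n$. The actions of $S$ and $A^0$ on $y_i$ are covered by (\ref{slow}), and $A^+$ does not act on an isolated point. For the action of $A^-$ on $y_i$, we shift $y_i$ to combine the terms $z$ and $-z$. This gives a multiple of
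$$\sum_za(z)\sum_{[x,\y]}\overline{\nabla_{i+1,z}h'(x,\y)}\ \tilde u_{n+|E|}(x+E,\y,y_i+z).$$
The first factor tends to zero in norm. The second is bounded in norm by (\ref{T2}), as its argument contains two pairs at bounded distance. This proves (d).

By (a), $A^+\chi_1=\theta W$. So (b)--(d) say that $(\chi_j)_{j\ge2}$ is a finite energy solution of (\ref{cell}) with right side $\theta W$. By Proposition \ref{liouville}, it equals $\theta\chi^*$ modulo constants. As $W$ sums to zero,
$$\frac12\sum_zW(\{0,z\})\Lambda(\{0,z\})\to\theta\<W,\chi^*\>=\theta(\kappa-\kappa_0).$$
This proves (\ref{minus}), and hence (\ref{eq}).

{\it Step 4.} Define
$$r_n=GU_n-VU_{n-1}-g_n,\qquad\vartheta_n=\lim_{\delta\downarrow0}\ \limsup\|P^\delta r_n\|_{1/G},$$
where the upper limit is along the fixed sequence. By (\ref{apriori}) and (\ref{M1}), $\|r_n\|_{1/G}\le C/n$. The second argument in (\ref{eq}) equals
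$$r_n+V^*G^{-1}r_{n+1}+(V^*G^{-1}V-D\Gamma)U_n .$$
So, for $v$ as in Step 2, (\ref{M3}) gives $\<v,r_n\>=-\<Vv,G^{-1}r_{n+1}\>+o(1)$. It also gives $\|Vv\|_{1/G}\le1+o(1)$. For fixed $\delta'>0$, we have $\|(1-P^{\delta'})Vv\|_{1/G}\to0$ by (\ref{crude}) and (\ref{par}). Therefore $\limsup|\<v,r_n\>|\le\vartheta_{n+1}$.

By a diagonal argument, the subsequence, $\delta$ and $v$ can be chosen so that $|\<v,r_n\>|\to\vartheta_n$. Hence $\vartheta_1\le\vartheta_2\le\dots\le\vartheta_n\le C/n$, and $\vartheta_1=0$. In degree one the only momentum is $k$, so this means that
$$\sqrt{\lambda/G(k)}\ \big|G(k)\<\e,(\lambda-L_k)^{-1}\e\>-1\big|\to0 .$$
Multiplying by $\sqrt{\lambda/G(k)}\le1$ finishes the proof. \qed

We now pass to fixed times. Six applications of Proposition \ref{res} give
$$|\<\e,(\zeta-L_k)^{-6}\e\>|\le C(\Re\zeta)^{-3}\big(|\zeta|+\Sigma(k)\big)^{-3}.$$
Differentiate the Laplace transform in Proposition \ref{fiber} five times, and invert it. For $t,u>0$,
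$$u^5\varphi_{ut}(k)=\frac{5!}{2\pi}\int_\R e^{(1+i\omega)u}\,t^{-6}\Big\<\e,\Big(\frac{1+i\omega}t-L_k\Big)^{-6}\e\Big\>\,d\omega .$$
The integrand is at most $Ce^u(1+|\omega|+t\Sigma(k))^{-3}$ in modulus. It follows that
\begin{equation}\label{decay}
|\varphi_t(k)|\le C\big(1+t\Sigma(k)\big)^{-2}.
\end{equation}
It also follows that the functions $u\mapsto\varphi_{ut}(k)$ are equicontinuous on compact subsets of $(0,\infty)$, uniformly in $t$ and $k$.

For $\xi\in\R^2\setminus\{0\}$, let $k_t(\xi)$ have components $\xi_\parallel/\sqrt{D_tt}$ and $\xi_\perp/\sqrt{\kappa t}$. If $\lambda=c/t$ with $c>0$, then $tG(k_t(\xi))\to c+|\xi|^2$. By Proposition \ref{limit},
$$\int_0^\infty e^{-cu}\varphi_{ut}(k_t(\xi))\,du\to\frac1{c+|\xi|^2}.$$
Since $|\varphi|\le1$, equicontinuity and the uniqueness of Laplace transforms give $\varphi_t(k_t(\xi))\to e^{-|\xi|^2}$.

Finally, with $y=x-(1-2\rho)mt$ and $dk$ Lebesgue measure,
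$$p_t(0,x)=\frac1{4\pi^2}\int_{\T^2}e^{-ik\cdot y}\varphi_t(k)\,dk .$$
By (\ref{decay}), the region $|k|>t^{-1/8}$ contributes $O(t^{-3/2})$. In the remaining region substitute $k=k_t(\xi)$, with Jacobian $(t\sqrt{\kappa D_t})^{-1}$. There $t\Sigma(k)\ge C^{-1}|\xi|^2$, so that $|\varphi_t(k)|\le C(1+|\xi|^2)^{-2}$. By dominated convergence, $\varphi_t(k_t(\xi))1(|k_t(\xi)|\le t^{-1/8})$ tends to $e^{-|\xi|^2}$ in $L^1(\R^2)$. Its Fourier transform then converges uniformly, which is Proposition \ref{llt}. \qed

\subsection{Proof of Proposition \ref{occ}}

When $\rho=1/2$, we have $4\pi\sqrt{\kappa D}=(6\pi^2\kappa|m|^2)^{1/3}$. The two asymptotic formulas thus follow from Proposition \ref{llt} and (\ref{var}). For the invariance principle we use positive dependence, following Newman and Wright \cite{N,NW}. Such arguments were applied to exclusion processes in \cite{Sclt}.

\head{Fourth Moments.} Let $t\ge2$, and let $g$ be the Green function of the $s$-walk killed at rate $1/t$. Then
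$$\frac1t\sum_xg(x)^2+\frac12\sum_{x,y}s(y-x)(g(y)-g(x))^2=g(0)\le C\log t .$$
The function $F=\sum_xg(x)(\eta_x-1/2)$ solves $(t^{-1}-\frac12(L+L^*))F=\eta_0-1/2$. Let $M$ and $M^*$ be its Dynkin martingales for the process on $[0,t]$ and for its time reversal. The usual forward--backward decomposition reads
$$X(t)=\frac12(M_t+M_t^*)+\frac1t\int_0^tF(\eta(u))\,du .$$
Both martingales have predictable quadratic variation at most $Ct\log t$, and jumps at most $C\sqrt{\log t}$. The inequalities of Burkholder--Rosenthal and Khintchine give
\begin{equation}\label{four}
E_\rho[X(t)^4]\le C(t\log t)^2 .
\end{equation}

\head{Finite-Dimensional Distributions.} Let $X_1,\dots,X_N$ be the increments of $X$ over consecutive intervals. An increasing function of $X_1,\dots,X_{j-1}$ and an increasing function of $X_j$ have non-negative covariance. To see this, condition on the configuration at the time which separates them. The two functions are conditionally independent. Their conditional means are increasing, since the process and its reversal are attractive. Harris's inequality for $P_\rho$ then applies.

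It follows that $|{\rm Cov}(f,g)|\le{\rm Cov}(f_1,g_1)$ whenever $f_1\pm f$ and $g_1\pm g$ are increasing functions of these two kinds. Apply this to sines and cosines, with $f_1=\sum_{i<j}|\theta_i|X_i$ and $g_1=|\theta_j|X_j$. By induction we get Newman's inequality
\begin{equation}\label{newman}
\Big|E_\rho e^{i\sum\theta_jX_j}-\prod_jE_\rho e^{i\theta_jX_j}\Big|\le4\sum_{i<j}|\theta_i\theta_j|\,{\rm Cov}(X_i,X_j).
\end{equation}
Cut $[0,t]$ into $N=\lfloor(\log t)^2\rfloor$ equal intervals. The covariances add up to $\frac12(\sigma_t^2-N\sigma_{t/N}^2)=o(\sigma_t^2)$. So, in the limit, the increments may be replaced by independent copies. By (\ref{four}), $NE_\rho[X(t/N)^4]/\sigma_t^4\to0$. Lyapunov's theorem shows that $X(t)/\sigma_t$ is asymptotically standard normal.

For fixed $0=u_0<u_1<\dots<u_N$, the covariances of the increments over $[u_{j-1}t,u_jt]$ also add up to $o(\sigma_t^2)$. So (\ref{newman}) gives the finite-dimensional distributions of Brownian motion.

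\head{Tightness.} Fix $x>0$ and a finite grid in $[0,t]$. The event that $X$ has exceeded $x$ at one of the first $j$ grid times is increasing. Its indicator therefore has non-negative covariance with the next increment. Summing over $j$ and refining the grid, we get $xP_\rho(\mathcal A)\le E_\rho[X(t);\mathcal A]$ for $\mathcal A=\{\sup_{u\le t}X(u)>x\}$. The same argument applies to $-X$. Consequently
$$x^2P_\rho\Big(\sup_{u\le t}|X(u)|>x\Big)\le4E_\rho\big[X(t)^2;\,|X(t)|>x/2\big].$$
The variables $X(t)^2/\sigma_t^2$ have mean one and converge in law to a variable of mean one. They are thus uniformly integrable as $t\to\infty$. Since $\sigma_{\delta t}^2/\sigma_t^2\to\delta$, we conclude for each $\epsilon>0$ that
$$\lim_{\delta\downarrow0}\ \limsup_{t\to\infty}\ \frac1\delta P_\rho\Big(\sup_{u\le\delta t}|X(u)|>\epsilon\sigma_t\Big)=0 .$$
As $X$ has stationary increments, this proves tightness. \qed

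\begin{thebibliography}{99}
\bibitem{BKS} H. van Beijeren, R. Kutner and H. Spohn, Excess noise for driven diffusive systems. {\it Phys. Rev. Lett.} {\bf 54} (1985), 2026--2029.
\bibitem{B} C. Bernardin, Fluctuations in the occupation time of a site in the asymmetric simple exclusion process. {\it Ann. Probab.} {\bf 32} (2004), 855--879.
\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.
\bibitem{GYZ} C. Gu, L. Yang and L. Zhao, Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442.
\bibitem{HO} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules. {\it Phys. Rev. A} {\bf 16} (1977), 1782--1785.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau, Superdiffusivity of asymmetric exclusion process in dimensions one and two. {\it Comm. Math. Phys.} {\bf 244} (2004), 455--481.
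\bibitem{LY} C. Landim and H.-T. Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes. {\it Probab. Theory Related Fields} {\bf 108} (1997), 321--356.
\bibitem{Liggett} T. M. Liggett, {\it Interacting Particle Systems}. Springer, New York, 1985.
\bibitem{M} Q. Moulard, Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
\bibitem{N} C. M. Newman, Normal fluctuations and the FKG inequalities. {\it Comm. Math. Phys.} {\bf 74} (1980), 119--128.
\bibitem{NW} C. M. Newman and A. L. Wright, Associated random variables and martingale inequalities. {\it Z. Wahrsch. Verw. Gebiete} {\bf 59} (1982), 361--371.
\bibitem{Sclt} S. Sethuraman, Central limit theorems for additive functionals of the simple exclusion process. {\it Ann. Probab.} {\bf 28} (2000), 277--302; correction, {\bf 34} (2006), 427--428.
\bibitem{S} S. Sethuraman, Superdiffusivity of occupation-time variance in 2-dimensional asymmetric exclusion processes with density $\rho=1/2$. {\it J. Stat. Phys.} {\bf 123} (2006), 787--802. arXiv:math/0410183.
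\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes. {\it Comm. Pure Appl. Math.} {\bf 53} (2000), 972--1006.
\bibitem{Yau} H.-T. Yau, $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. {\it Ann. of Math.} {\bf 159} (2004), 377--405.
\end{thebibliography}

\end{document}
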